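\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\cT}{\mathcal T}\newcommand{\cR}{\mathcal R}
\newcommand{\id}{\mathrm{id}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\varepsilon}\newcommand{\ph}{\varphi}

\theoremstyle{plain}
\newtheorem*{MTone}{Main Theorem 1}
\newtheorem*{MTtwo}{Main Theorem 1$'$}
\newtheorem*{Others}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{Main}{Theorem}\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{On the optimality of the Bruno--R\"ussmann Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a real analytic Hamiltonian with two degrees of freedom, or a real analytic area preserving map, whose Birkhoff Normal Form at a non-resonant elliptic equilibrium is linear. By a theorem of Bruno and R\"ussmann, it is analytically linearizable if its rotation number satisfies Bruno's condition. We prove that this condition is necessary. For every irrational non-Bruno number we construct a real analytic system with this rotation number which is $C^\infty$ conjugate to its linear part, and which has no analytic first integral besides the energy, either near the equilibrium or near any of the invariant tori around it. This is the real symplectic counterpart of Yoccoz's theorem on holomorphic germs. It determines exactly the frequencies at which a trivial Birkhoff Normal Form implies integrability.
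\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with two kinds of real analytic conservative systems near an elliptic equilibrium. The first are the flows $\dot x=-\partial_yH$, $\dot y=\partial_xH$ of Hamiltonians $H:(\R^2\times\R^2,0)\to\R$ of the form
\begin{equation}\label{ham}
H=H_\omega+O^3(x,y),\qquad H_\omega=\omega_1r_1+\omega_2r_2,\qquad r_j=\tfrac12(x_j^2+y_j^2),
\end{equation}
where the \emph{rotation number} $\omega_1/\omega_2$ is irrational. The second are the area preserving maps
\begin{equation}\label{map}
f:(\R^2,0)\to(\R^2,0),\qquad f=R_\varpi+O^2(x,y),
\end{equation}
where $R_\varpi$ is the rotation of angle $2\pi\varpi$ and the rotation number $\varpi$ is irrational.

\subsection{Birkhoff Normal Forms}
A formal symplectic change of coordinates turns \eqref{ham} into a formal series in $r_1,r_2$, and \eqref{map} into a rotation whose angle is a formal series in $x^2+y^2$ \cite{Bi}. This series is the \emph{Birkhoff Normal Form} (BNF). The change of coordinates is in general divergent, by Siegel \cite{Si}. So is the BNF itself, by the dichotomy of P\'erez-Marco \cite{PM2} and the work of Krikorian \cite{Kr}. The latter derives divergence from dynamical consequences of convergence, and asks to what extent a convergent BNF forces analytic integrability.

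The model for such a rigidity statement concerns a \emph{trivial} BNF, that is, a system formally conjugate to $H_\omega$ or to $R_\varpi$. An irrational number with convergents $P_j/Q_j$ is a \emph{Bruno number} if
\begin{equation}\label{bruno}
\sum_j\frac{\log Q_{j+1}}{Q_j}<\infty .
\end{equation}

\begin{Others}[Bruno \cite{Br}, R\"ussmann \cite{Ru1,Ru2}]
If a real analytic system \eqref{ham} or \eqref{map} has a trivial BNF and a Bruno rotation number, then near the origin it is conjugate to its linear part by a real analytic symplectic map.\footnote{Any analytic linearization can be made symplectic. It carries the symplectic form to a form invariant under the torus generated by the linear dynamics, and one applies the equivariant Darboux Theorem.}
\end{Others}

What happens to this theorem without an arithmetic assumption is recorded as open in \cite[\S1.1]{Kr}, where it is linked to Birkhoff's question on pseudo-rotations (see also \cite{FK}). Berger \cite{Be1,Be2} has since realized the Anosov--Katok method \cite{AK} in the analytic category, and has obtained unstable elliptic fixed points. Some assumption is therefore needed. In those examples the rotation number is produced by the construction, and it has to be extremely well approximated by rationals. This leaves the following problem.

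\begin{question}
For which rotation numbers does a trivial BNF imply analytic integrability?
\end{question}

For holomorphic germs of $(\C,0)$, the analogous problem was solved by Yoccoz \cite{Yo}: condition \eqref{bruno} is necessary as well as sufficient for linearization. His theorem has been transferred to saddles of holomorphic foliations \cite{PMY} and to hyperbolic Bishop surfaces \cite{Ch}. Its version on the circle has been transferred to the persistence of invariant curves of twist maps \cite{Bo}. It also settles the Question for \emph{complex} symplectic germs, because the cotangent lift $(z,w)\mapsto(g(z),w/g'(z))$ of a non-linearizable germ $g$ has a trivial BNF.

This lift says nothing about a real elliptic point, where complex conjugation exchanges $z$ and $w$. Genericity arguments do not apply either, since triviality of the BNF amounts to infinitely many nonlinear conditions. We show that the answer is nevertheless the same.

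\begin{MTone}[Hamiltonian flows]
Let $\omega_1/\omega_2$ be irrational. The following are equivalent.
\begin{enumerate}
\item[(i)] $\omega_1/\omega_2$ is a Bruno number.
\item[(ii)] Every real analytic Hamiltonian \eqref{ham} with trivial BNF has a convergent normalizing transformation.
\item[(iii)] Every real analytic Hamiltonian \eqref{ham} with trivial BNF has, near the origin, a real analytic first integral $G$ with $dG\wedge dH\not\equiv0$.
\end{enumerate}
\end{MTone}

\begin{MTtwo}[Area preserving maps]
Let $\varpi$ be irrational. The following are equivalent.
\begin{enumerate}
\item[(i)] $\varpi$ is a Bruno number.
\item[(ii)] Every real analytic area preserving map \eqref{map} with trivial BNF is analytically conjugate to $R_\varpi$ near the origin.
\item[(iii)] Every such map has a non-constant real analytic first integral near the origin.
\end{enumerate}
\end{MTtwo}

These statements cover the non-Bruno numbers with $\log Q_{j+1}=o(Q_j)$. For such numbers the linearized conjugacy equation is always analytically solvable, so no single small divisor accounts for the divergence.

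\subsection{Invariant tori}
The counterexamples are as regular as possible on the real phase space, and their non-integrability is not confined to the equilibrium. By a \emph{standard torus} we mean a set $\{r_1=a_1,\ r_2=a_2\}\subset\R^4$ with $a_1,a_2>0$.

\begin{Main}\label{thA}
Let $\omega_1/\omega_2$ be irrational and non-Bruno, and let $R,\e>0$. There exist a real analytic Hamiltonian $H$ of the form \eqref{ham}, holomorphic with $|H-H_\omega|<\e$ on the ball of radius $2R$ of $\C^4$, and a $C^\infty$ symplectic embedding $h$ of the real open ball $B_R$ into $B_{2R}$, tangent to the identity at $0$, with the following properties.
\begin{enumerate}
\item $H\circ h=H_\omega$. In particular, the BNF of $H$ is trivial.
\item The restriction of $h$ to each standard torus $\cT\subset B_R$ is real analytic.
\item For each such $\cT$, every real analytic first integral of the flow of $H$, defined on a connected neighborhood of $h(\cT)$ in its energy level, is constant.
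\end{enumerate}
\end{Main}

Thus an analytic Hamiltonian can be $C^\infty$ integrable near a non-resonant elliptic equilibrium, with analytic Liouville tori, without being analytically integrable. A Poincar\'e section gives analytic pseudo-rotations with any prescribed non-Bruno rotation number.

\begin{Main}\label{thB}
Let $\varpi$ be irrational and non-Bruno. There is a real analytic area preserving diffeomorphism $f$ of the closed unit disk which is conjugate to $R_\varpi$ by a $C^\infty$ area preserving diffeomorphism, and which has the following properties. Its invariant circles are analytic, and $f$ is analytically conjugate to a rotation on each of them. It has no non-constant real analytic first integral near its fixed point, nor near any of its invariant circles.
\end{Main}

Near one of these circles, $f$ is an example in the Action-Angle setting of \cite{Kr}. For earlier examples near invariant tori, with exponentially Liouvillian frequencies or with more degrees of freedom, see \cite{FF}.

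Theorem \ref{thA} also gives counterexamples with $d\ge3$ degrees of freedom, for every non-resonant frequency vector in which the ratio of two components is non-Bruno. Indeed, a convergent normalization of $H+\sum_{j\ge3}\omega_jr_j$ would provide an analytic first integral $r_1+O^3$, and its restriction to $\R^4$ would contradict (3). We do not claim a characterization when $d\ge 3$. With more frequencies, Bruno's condition is known not to be necessary in a related problem \cite{AC}. Our examples are Lyapunov stable, so they do not decide whether \eqref{bruno} is also necessary in R\"ussmann's stability theorem \cite{Ru2}.

\subsection{Some words on the proofs}
The general plan is that of Yoccoz \cite{Yo} and P\'erez-Marco \cite{PM1}. One starts from the linear system at a remote resonance, goes back through the resonances one at a time by gluing and uniformizing, and takes a limit. The use of conjugacies adapted to a resonance comes from \cite{AK}. The idea of making such a construction analytic by changing the complex structure of the phase space appears in \cite{Be1,Be2}. What has to be found is a gluing which is symplectic, respects the real structure, leaves the BNF unchanged, and gains one term of the series \eqref{bruno}.

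\subsubsection*{The resonant shear}
In complex coordinates $(z,w)$, with actions $I_j=z_jw_j$, a resonance $k$ of size $q$ and small divisor $\delta$ defines a monomial $X=z^k$. The symplectic shear $S(z,w)=(z,w+q^{-1}\nabla X)$ satisfies $H_\omega\circ S=H_\omega+q^{-1}\delta X$. This Hamiltonian is close to $H_\omega$ as long as $|X|\ll|\delta|^{-1}$, whereas $S$ is close to the identity only where $|X|\ll1$. Between these thresholds lies a \emph{cap}, of logarithmic depth $q^{-1}\log|\delta|^{-1}$.

\subsubsection*{Gluing}
On the part of the cap where $I\circ S$ is outside the ball of admissible actions, orbits escape. No invariant survives there, and every small enough perturbation of the Hamiltonian is symplectically trivial (Section \ref{sec:coh}). A Hamiltonian which is only defined on the domain with its cap removed can therefore be glued to $H_\omega\circ S$. Up to conjugacy, it extends over the cap (Section \ref{sec:glue}).

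\subsubsection*{The real structure}
The conjugate cap, where $w^k$ is large, must be filled at the same time, and the two shears do not commute. If one simply cut deeper at each step, the two caps would meet after finitely many steps. We tilt them instead, by means of a real twist map. After $n$ steps the domain has the shape
\[
u\cdot\log|z|+K\im(u\cdot I)<0,\qquad u\cdot\log|w|-K\im(u\cdot I)<0,
\]
where $u$ is the direction of the resonances and $K$ is a sum of terms of Bruno's series. The caps remain disjoint and the real phase space is never cut, which gives the smooth conjugacy. But when $K\to\infty$ the caps come within distance $O(1/K)$ of every real torus. The complex orbits which they contain then rule out analytic first integrals.

\subsection{Organization of the paper}
Section \ref{sec:not} introduces the domains and selects the resonances. Section \ref{sec:coh} treats the cohomological equation in the escaping region. The gluing step is Proposition \ref{glue} of Section \ref{sec:glue}. We iterate it in Section \ref{sec:lim}, and prove non-integrability in Section \ref{sec:non}. The proofs of the theorems are completed in Section \ref{sec:end}. The Appendix contains a quantitative splitting lemma for holomorphic maps.

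\section{Notations, preliminaries}\label{sec:not}

Until Section \ref{sec:end} we fix $\omega$, with $\omega_1/\omega_2$ irrational and non-Bruno. Unless otherwise stated, $C$ denotes constants that depend only on $\omega$ and may change from line to line. We write $|\cdot|$ for the Hermitian norm, $a\cdot b=\sum a_jb_j$, and $\|\cdot\|_V$ for the supremum norm on $V$. If $V\subset\C^4$ is open, we set
\[
V^s=\{\xi:\ \dist(\xi,\C^4\smallsetminus V)>s\}.
\]

\subsection{Complex coordinates}
Choose signs $s_j=\pm1$ such that $\alpha_j=s_j\omega_j$ satisfy $\alpha_1>0>\alpha_2$. On the complexified phase space we use the unitary coordinates $\xi=(z,w)$ given by
\[
z_j=\frac{x_j+is_jy_j}{\sqrt2},\qquad w_j=s_j\,\frac{x_j-is_jy_j}{\sqrt2},\qquad I_j=z_jw_j=s_jr_j .
\]
The symplectic form is $\Omega=i\sum dz_j\wedge dw_j$, and $H_\omega=\alpha\cdot I$. The flow of $H_\omega$ is $(z_j,w_j)\mapsto(e^{i\alpha_jt}z_j,e^{-i\alpha_jt}w_j)$. We denote by $L$ the derivation along it. Orbits are always taken for real time, even when they lie in $\C^4$.

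The real phase space is the fixed set of the antilinear isometry
\[
\sigma(z,w)=\big((s_j\bar w_j)_j,(s_j\bar z_j)_j\big).
\]
A function $F$ is \emph{real-symmetric} if $F\circ\sigma=\bar F$, and a map is real-symmetric if it commutes with $\sigma$.

Let $u$ be the unit vector with positive entries such that $u\cdot\alpha=0$. We put
\[
Y=u\cdot I,\qquad p=u_1\log|z_1|+u_2\log|z_2|\in[-\infty,\infty).
\]
Since $u_1+u_2\ge1$,
\begin{equation}\label{pp}
p\le\log|\xi|\ \text{ if }|\xi|\le1,\qquad\quad p+p\circ\sigma\le\log|I|\ \text{ if }|I|\le1 .
\end{equation}

\subsection{Twisted domains}
For $K\in\R$, the \emph{twist}
\[
T_K:(z_j,w_j)\mapsto(e^{-iKu_jY}z_j,\ e^{iKu_jY}w_j)
\]
is the time $-K$ map of the Hamiltonian $Y^2/2$. It is symplectic and real-symmetric, it preserves $I$, and
\[
p_K:=p\circ T_K=p+K\im Y .
\]
We fix $\rho=1/20$. For large $N$, define
\begin{gather*}
U(0,N)=\{p<-1/N,\quad p\circ\sigma<-1/N,\quad |I|<\rho-1/N,\quad|\xi|<N\},\\
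U(K,N)=T_K^{-1}\big(U(0,N)\big).
\end{gather*}
These open sets increase with $N$. They are $\sigma$-invariant, and they are pseudoconvex because they are cut out of a ball by plurisubharmonic functions. The set $U(0,N)$ is star-shaped with respect to the origin.

Suppose that $|K|\le3\log N$. The maps $T_{\pm K}$ and their derivatives are then bounded by $N^C$ on $\{|\xi|\le N^2,\ |I|\le1\}$, and $e^p$ is H\"older continuous there, with constant at most $N^C$. Hence
\begin{equation}\label{margin}
U(K,N)\subset U(K,2N)^{s}\qquad\text{for } s=N^{-C}.
\end{equation}

\subsection{Resonances}
To $k\in\N^2\smallsetminus\{0\}$ we associate
\[
q=k\cdot u,\qquad\delta=k\cdot\alpha\ne0,\qquad v=k/q,\qquad X=z_1^{k_1}z_2^{k_2}.
\]
Then $k=qu+\delta\alpha/|\alpha|^2$. In particular $u\cdot v=1$, $|v|\ge1$ and $|v-u|\le C|\delta|$. We call $k$ a \emph{resonance} if
\begin{equation}\label{res}
|\delta|\le e^{-\sqrt q}.
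\end{equation}
We always assume that $q$ is large. Any fixed power of $q$ is then negligible compared with any fixed positive power of $|\delta|^{-1}$.

\begin{lemma}\label{arith}
There is a sequence of resonances, with sizes $q_n$ and divisors $\delta_n$ $(n\ge1)$, and with $q_1$ as large as we wish, such that
\[
q_{n+1}\ge\delta_n^{-2},\qquad\sum_n\kappa_n=\infty,\qquad\text{where }\ \kappa_n=\min\Big(1,\frac{\log|\delta_n|^{-1}}{q_n}\Big).
\]
\end{lemma}

\begin{proof}
Let $P_j/Q_j$ be the convergents of the non-Bruno number $-\alpha_1/\alpha_2$. For $k=(Q_j,P_j)$ we have $q\asymp Q_j$ and $|\delta|\asymp1/Q_{j+1}$. So the sum of the numbers $\min(1,q^{-1}\log|\delta|^{-1})$ over these vectors diverges. The vectors that violate \eqref{res} contribute at most $C\sum Q_j^{-1/2}<\infty$, and we discard them.

Three consecutive remaining vectors $k,k',k''$ satisfy $q'\ge(C|\delta|)^{-1}$ and $q''\ge C^{-1}e^{\sqrt{q'}}$. Hence $q''\ge\delta^{-2}$ when $q$ is large. Keep every second vector, choosing the parity for which the sum still diverges, and drop finitely many initial terms.
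\end{proof}

\begin{lemma}\label{elem}
There are constants $C_1\ge1$ and $b\ge2$ such that the following holds for every resonance with $q$ large.
\begin{enumerate}
\item[(a)] If $|z|\le2q$, and if $|X|\ge e^{-q}$ or $p\ge-1$, then $\big|\log|z_j|\big|\le C_1\log q$ for $j=1,2$.
\item[(b)] If $\big|\log|z_j|\big|\le4C_1\log q$ for $j=1,2$, then $\big|\log|X|-qp\big|\le1/10$.
\item[(c)] If, in addition to the assumption of (b), $e^{-\sqrt q}\le|X|\le1/2$ and $|I|\le\rho-1/(8q)$, then $\xi\in U(0,q^b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The entries of $u$ and $v$ are bounded away from $0$. So an upper bound for both numbers $\log|z_j|$, together with a lower bound for $u\cdot\log|z|$ or for $v\cdot\log|z|$, gives (a). Item (b) follows from $|k-qu|\le C|\delta|$.

In (c) we have $-1<p<-1/(2q)$ by (b). Then $p\circ\sigma<-1$ by \eqref{pp}. Finally $|w_j|=|I_j/z_j|\le q^{4C_1}$, so $b=4C_1+2$ will do.
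\end{proof}

The \emph{shear} associated with $k$ is the polynomial symplectic automorphism $S(z,w)=(z,w+q^{-1}\nabla X(z))$. It satisfies
\begin{equation}\label{shear}
w_j\circ S=w_j+v_jX/z_j,\qquad I\circ S=I+vX,\qquad H_\omega\circ S=H_\omega+q^{-1}\delta X .
\end{equation}

\section{Cohomological equations and conjugations}\label{sec:coh}

Fix a resonance $k$. In this section we show that $H_\omega$ is rigid on a region where the argument of $X/(v\cdot I)$ omits an interval. No condition on averages, and no small divisor other than $\delta$, will appear.

\subsection{The domains $M_s$}
Put $\ell=(k_2\log|z_1|-k_1\log|z_2|)/|k|$. For $0\le s\le1$, consider the rectangle
\[
\cR_s=\{t\in\C:\ -2\log q+s<\operatorname{Re}t<2-s,\ \ |\im t|<3-s\}.
\]
Let $M_s$ be the set of points with $z_1z_2\ne0$ such that
\[
|I|<\rho-\frac{1+s}{8q},\qquad|v\cdot I|>\frac{1+s}{20q},\qquad|\ell|<3C_1\log q-s,\qquad \frac X{v\cdot I}\in\exp(\cR_s).
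\]
Since $3<\pi$, the function $t=\log\big(X/(v\cdot I)\big)\in\cR_0$ is single-valued and holomorphic on $M_0$.

On $M_0$ we have $q^{-4}\le|X|\le e^2|v|\rho<1/2$. The coordinates of the vector $(\log|z_1|,\log|z_2|)$ in a suitable orthonormal basis are $|k|^{-1}\log|X|$ and $\ell$. Hence $\big|\log|z_j|\big|\le4C_1\log q$, and Lemma \ref{elem}(c) gives
\begin{equation}\label{MinU}
M_0\subset U(0,q^b).
\end{equation}
The gradients of $I$, $\ell$ and $t$ are bounded by $q^C$ on $M_0$. Therefore
\begin{equation}\label{Mmargin}
\dist(M_s,\C^4\smallsetminus M_{s'})\ge(s-s')\,q^{-C}\qquad(0\le s'<s\le1).
\end{equation}

\subsection{Solution of the cohomological equation}

\begin{lemma}\label{coh}
Let $0\le s'<s\le1$, and let $F$ be bounded and holomorphic on $M_{s'}$. There is a holomorphic function $\chi$ on $M_s$ such that
\[
L\chi=F,\qquad\|\chi\|_{M_s}\le\frac{q^C}{|\delta|\,(s-s')}\,\|F\|_{M_{s'}} .
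\]
\end{lemma}

\begin{proof}
Consider the two commuting complex flows which preserve $I$ and act on $z$ by
\[
P_\theta z=(e^{ik_2\theta}z_1,\ e^{-ik_1\theta}z_2),\qquad \Lambda_\zeta z=(e^{\zeta k_1/|k|^2}z_1,\ e^{\zeta k_2/|k|^2}z_2).
\]
The map $P_\theta$ preserves $t$ and adds $-|k|\im\theta$ to $\ell$. The map $\Lambda_\zeta$ preserves $\ell$ and adds $\zeta$ to $t$. Write $\alpha=\delta k/|k|^2+\nu(k_2,-k_1)$ with $\nu\in\R$. Then $L=\nu\partial_\theta+i\delta\partial_\zeta$, where $\partial_\theta$ and $\partial_\zeta$ are the generators of the two flows.

Expand $F=\sum_{n\in\Z}F_n$, where $F_n=\frac1{2\pi}\int_0^{2\pi}e^{-in\theta}F\circ P_\theta\,d\theta$. Shifting the contour, we get on the closure of $M_s$
\[
|F_n|\le\exp\Big(-\frac{|n|(s-s')}{2|k|}\Big)\|F\|_{M_{s'}} .
\]
Let $t_n$ be the left endpoint of the interval $\cR_s\cap\R$ if $n\nu/\delta\ge0$, and its right endpoint otherwise. For $\xi\in M_s$, set
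\[
\chi_n(\xi)=\frac1{i\delta}\int_{t_n-t(\xi)}^0e^{n\nu\zeta/\delta}\,F_n(\Lambda_\zeta\xi)\,d\zeta,
\]
the integral being taken along a segment. The points $\Lambda_\zeta\xi$ lie in the closure of $M_s$, because $\cR_s$ is convex. By the choice of $t_n$, the exponential has modulus at most $1$. So $\|\chi_n\|_{M_s}\le C|\delta|^{-1}(\log q)\|F_n\|_{M_s}$.

We have $\partial_\theta\chi_n=in\chi_n$ and $i\delta\partial_\zeta\chi_n=F_n-in\nu\chi_n$. Thus $L\chi_n=F_n$, and $\chi=\sum\chi_n$ has the required properties.
\end{proof}

\subsection{Conjugation to the linear model}

\begin{prop}\label{triv}
If $H'$ is holomorphic on $M_0$ and $\|H'-H_\omega\|_{M_0}\le\delta^2$, there is a holomorphic symplectic map $\Psi:M_1\to M_0$ such that
\[
H'\circ\Psi=H_\omega,\qquad\|\Psi-\id\|_{M_1}\le|\delta|^{1/2}.
\]
\end{prop}

\begin{proof}
Let $s_j=1-2^{-j}$ and $F^{(0)}=H'-H_\omega$. Suppose that $F^{(j)}$ is holomorphic on $M_{s_j}$, and denote its supremum norm by $|\delta|e_j$. Solve $L\chi=F^{(j)}$ on $M_{(s_j+s_{j+1})/2}$ by Lemma \ref{coh}.

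By \eqref{Mmargin} and Cauchy's inequalities, the Hamiltonian vector field of $\chi$ is bounded by $(2^jq)^Ce_j$ on a $(2^jq)^{-C}$-neighborhood of $M_{s_{j+1}}$. If $e_j$ is smaller than a suitable negative power of $2^jq$, its flow $\Psi_j^a$, $0\le a\le1$, maps $M_{s_{j+1}}$ into that neighborhood. The derivative of $H_\omega$ along this flow is $-L\chi=-F^{(j)}$. Hence $(H_\omega+F^{(j)})\circ\Psi^1_j=H_\omega+F^{(j+1)}$, where
\[
F^{(j+1)}=\int_0^1\big(F^{(j)}\circ\Psi_j^1-F^{(j)}\circ\Psi_j^a\big)\,da .
\]
It follows that $e_{j+1}\le(2^jq)^Ce_j^2$.

Since $e_0\le|\delta|\le e^{-\sqrt q}$, induction gives $e_j\le|\delta|^{(3/2)^j}$, and the smallness condition holds at every step. The compositions $\Psi_0^1\circ\dots\circ\Psi_j^1$ converge uniformly on $M_1$. Their limit $\Psi$ is $q^C|\delta|$-close to the identity and satisfies $H'\circ\Psi=H_\omega$.
\end{proof}

\section{The gluing step}\label{sec:glue}

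The next proposition says that, up to conjugacy, a Hamiltonian close to $H_\omega$ on a twisted domain extends to a less twisted one.

\begin{prop}\label{glue}
Let $k$ be a resonance with $q$ large enough, and let
\[
0\le K\le K'\le\log q,\qquad\kappa:=K'-K\le\min\big(1,\ q^{-1}\log|\delta|^{-1}\big).
\]
Define
\begin{align*}
V&=U(K,\sqrt q)\cap U(K',\sqrt q),\\
Z&=U(K,\sqrt q)\cap\{|I|<\rho/2,\quad1/q<|X\circ T_{K'}|<\rho/4\}.
\end{align*}
Let $H'$ be real-symmetric and holomorphic on $U(K',q^b)$, with $|H'-H_\omega|\le\delta^2$.

Then there exist a real-symmetric holomorphic function $H$ on $U(K,4\sqrt q)$, with $|H-H_\omega|\le1/q$, and holomorphic symplectic maps $\ph:V\to U(K,2\sqrt q)$ and $\psi:Z\to U(K,2\sqrt q)$, such that
\begin{equation}\label{twoconj}
H\circ\ph=H'\quad\text{on }V,\qquad\quad H\circ\psi=H'\circ T_{K'}^{-1}\circ S\circ T_{K'}\quad\text{on }Z .
\end{equation}
The map $\ph$ is real-symmetric. The maps $\ph-\id$ and $\psi-\id$, and their derivatives up to order $4$, are bounded by $1/q$.
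\end{prop}

The proof occupies the rest of this section. We take $T_{K'}\xi$ as the new variable, so that $K'$ becomes $0$ and $K$ becomes $-\kappa$. We keep the names $H'$, $V$ and $Z$.

Let $\tau=q^{-c}$, where the exponent $c\ge2$ will be chosen last. \emph{The constants $C$ below do not depend on $c$}; only the lower bound on $q$ does. We shall prove all the estimates with $q^C\tau$ in place of $1/q$.

\subsection{A covering}
Let $W=U(-\kappa,q)$. On $W$ we have $|\xi|\le2q$, $|I|<\rho-1/q$ and $p\le\kappa\rho$. By Lemma \ref{elem}(a),(b),
\begin{equation}\label{Xbound}
|X|\le2e^{\kappa\rho q}\le|\delta|^{-1/2}\qquad\text{on }W .
\end{equation}
This is the only place where we use the bound $\kappa\le q^{-1}\log|\delta|^{-1}$.

Put $J=I\circ S=I+vX$, and define
\begin{align*}
O&=W\cap\{|X|<2\tau,\quad|X\circ\sigma|<2\tau\},\\
B_+&=W\cap\{|X|>\tau,\quad|J|<\rho-1/(3q)\},\\
A_+&=W\cap\{|J|>\rho-2/(3q)\}.
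\end{align*}
Let $A_-=\sigma(A_+)$ and $B_-=\sigma(B_+)$, and let
\[
A=O\cup A_+\cup A_-,\qquad B=B_+\cup B_- .
\]
Clearly $W=A\cup B$. From $vX=J-I$ we get
\begin{equation}\label{XAB}
|X|>1/(4q)>2\tau\ \text{ on }A_+,\qquad\quad|X|\le2\rho\ \text{ on }B_+ .
\end{equation}
Moreover $|X|\,|X\circ\sigma|=|I_1^{k_1}I_2^{k_2}|\le\rho^{q}<\tau^2$ on $W$. So $A_+\cup B_+$ is disjoint from $A_-\cup B_-$, and the unions defining $A$ and $B$ are disjoint. The set $A\cap B$ is the disjoint union of $O\cap B_+$, $A_+\cap B_+$ and their images under $\sigma$.

\begin{lemma}\label{cover}
\begin{enumerate}
\item[(a)] The sets $O$ and $S(B_+)$ are contained in $U(0,q^b)$.
\item[(b)] $S(A_+\cap B_+)\subset M_1$.
\item[(c)] For some $\eta=q^{-C}$ one has $\dist(W\smallsetminus A,W\smallsetminus B)\ge4\eta$, and
\[
U(-\kappa,q/2)\subset W^{10\eta},\qquad V\subset O^{10\eta},\qquad Z\subset B_+^{10\eta}.
\]
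\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{elem}(a),(b), a point of $W$ with $p\ge-1/q$ satisfies $|X|\ge e^{-2}$. Hence $p<-1/q$ and $p\circ\sigma<-1/q$ on $O$, and $O\subset U(0,q^b)$. The shear does not change $z$, so the statement on $S(B_+)$ follows from \eqref{XAB} and Lemma \ref{elem}(a),(c).

(b) On $A_+\cap B_+$ we have $|I|<|J|$. The vectors $I$ and $J$ have the same component orthogonal to the real vector $v$, so $|v\cdot I|<|v\cdot J|$. In other words,
\[
\Big|1-|v|^2\frac X{v\cdot J}\Big|<1 .
\]
Thus $X/(v\cdot J)$ has positive real part and modulus less than $2$. By \eqref{XAB}, its modulus is greater than $1/q$, and $|v\cdot J|>1/(8q)$. Also $|J|<\rho-1/(4q)$, and $|\ell|\le2C_1\log q$ by Lemma \ref{elem}(a). These inequalities show that the image of the point under $S$ lies in $M_1$.

(c) Let $\xi\in W\smallsetminus A$. Replacing $\xi$ by $\sigma\xi$ if necessary, we have $|X(\xi)|\ge2\tau$ and $|J(\xi)|\le\rho-2/(3q)$. Then $|X(\xi)|\le2\rho$, and $|z_j|\ge q^{-C_1}$ by Lemma \ref{elem}(a). So the gradients of $\log|X|$ and $J$ are bounded by a fixed power of $q$ on a ball around $\xi$ whose radius is a fixed negative power of $q$. It follows that every point of $W$ within distance $q^{-C}$ of $\xi$ lies in $B_+$.

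The same argument and \eqref{margin} give the inclusion for $Z$. The other two inclusions also follow from \eqref{margin}, once we note that $W\cap U(0,2\sqrt q)\subset O$. Indeed, $|X|\ge2\tau$ implies $qp\ge\log\tau$ on $W$, which is incompatible with $p<-1/(2\sqrt q)$.
\end{proof}

\subsection{The transition map}
Define holomorphic functions $H_A$ on $A$ and $H_B$ on $B$ by
\[
H_A=H'\ \text{ on }O,\qquad H_A=H_\omega\circ S\ \text{ on }A_+,\qquad H_B=H'\circ S\ \text{ on }B_+,
\]
and extend them to $A_-$ and $B_-$ by real symmetry. This makes sense by Lemma \ref{cover}(a). By \eqref{shear} and \eqref{Xbound},
\begin{equation}\label{HAB}
\|H_A-H_\omega\|_A\le|\delta|^{1/2},\qquad\|H_B-H_\omega\|_B\le|\delta|^{1/2}.
\end{equation}

In view of \eqref{MinU}, Proposition \ref{triv} applies to $H'$ and provides a map $\Psi$. Using Lemma \ref{cover}(b), define $\gamma:A\cap B\to\C^4$ by
\[
\gamma=S^{-1}\ \text{ on }O\cap B_+,\qquad\gamma=S^{-1}\circ\Psi\circ S\ \text{ on }A_+\cap B_+,
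\]
and by real symmetry on the two other pieces. The map $\gamma$ is holomorphic and symplectic. Since $H'\circ\Psi=H_\omega$, we have
\begin{equation}\label{compat}
(H'\circ S)\circ\gamma=H_A\qquad\text{on }A\cap B_+ .
\end{equation}

On $O\cap B_+$, formula \eqref{shear} gives $|\gamma-\id|\le q^C\tau$. On $A_+\cap B_+$ we have $|\gamma-\id|\le q^C|\delta|^{1/2}$, by \eqref{Mmargin} and because the derivative of $S^{-1}$ is bounded by $q^C$ on $M_0$. Hence
\[
\|\gamma-\id\|_{A\cap B}\le q^C\tau .
\]

\subsection{Uniformization}
We may assume that $\eta\le1/(2q)$. If $c$ is large enough, Lemma \ref{split} of the Appendix applies. It gives real-symmetric holomorphic maps $g_A:A^\eta\to A$ and $g_B:B^\eta\to B$, which are $q^C\tau$-close to the identity and satisfy $\gamma\circ g_A=g_B$ on $A^\eta\cap B^\eta$.

By \eqref{compat} and real symmetry, the functions $H_A\circ g_A$ and $H_B\circ g_B$ agree on $A^\eta\cap B^\eta$. Since $\gamma$ is symplectic, so do the forms $g_A^*\Omega$ and $g_B^*\Omega$. We thus obtain a holomorphic function $\widetilde H$ and a closed holomorphic $2$-form $\widetilde\Omega$ on $W^\eta=A^\eta\cup B^\eta$. Both are real-symmetric. By \eqref{HAB} and Cauchy's inequalities,
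\[
|\widetilde H-H_\omega|+|\widetilde\Omega-\Omega|\le q^C\tau\qquad\text{on }U(-\kappa,q/2).
\]

We now restore the symplectic form by Moser's method \cite{Mo}. The domain $U(-\kappa,q/2)$ is the image under $T_\kappa$ of a star-shaped domain. The radial homotopy formula therefore gives a real-symmetric holomorphic $1$-form $\vartheta$ on it, with $d\vartheta=\widetilde\Omega-\Omega$ and $|\vartheta|\le q^C\tau$. For $0\le a\le1$, let $\Xi_a$ be the vector field defined by $\iota_{\Xi_a}(\Omega+a\,d\vartheta)=-\vartheta$.

For large $c$, \eqref{margin} shows that the time one map $\Theta$ of $\Xi_a$ is defined on $U(-\kappa,q/4)$. It is real-symmetric, it is $q^C\tau$-close to the identity, and $\Theta^*\widetilde\Omega=\Omega$. We set
\[
H=\widetilde H\circ\Theta\qquad\text{on }U(-\kappa,q/4)\supset U(-\kappa,4\sqrt q).
\]
Then $|H-H_\omega|\le q^C\tau$.

\subsection{End of the proof of Proposition \ref{glue}}
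The maps $g_A\circ\Theta$ and $g_B\circ\Theta$ preserve $\Omega$ and are $q^C\tau$-close to the identity. By Lemma \ref{cover}(c) and \eqref{margin}, they are defined on $q^{-C}$-neighborhoods of $V$ and of $Z$ respectively. On these neighborhoods,
\[
H=H'\circ(g_A\circ\Theta),\qquad\text{respectively}\qquad H=H'\circ S\circ(g_B\circ\Theta).
\]
For large $c$, the two maps have inverses $\ph$ and $\psi$ on smaller neighborhoods of the same type, and these inverses are $q^C\tau$-close to the identity. They satisfy $H\circ\ph=H'$ and $H\circ\psi=H'\circ S$. By \eqref{margin}, they send $V$ and $Z$ into $U(-\kappa,2\sqrt q)$.

Since $K'\le\log q$, returning to the original variable changes distances by a factor at most $q^C$. Cauchy's inequalities then bound the derivatives of $\ph-\id$ and $\psi-\id$ up to order $4$ by $q^C\tau$. It remains to fix $c$ so large that all the smallness conditions above hold and $q^C\tau\le1/q$. \qed

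\section{The Hamiltonian and its smooth linearization}\label{sec:lim}

\subsection{Iteration of the gluing step}
Take the resonances of Lemma \ref{arith}, with $q_1$ large, and let $S_n$ be the corresponding shears. Put
\[
K_1=0,\qquad K_{n+1}=K_n+\kappa_n,\qquad\mu_n=q_n^{-1/2}.
\]
Since $q_{n+1}\ge e^{2\sqrt{q_n}}$, we have
\begin{equation}\label{Kn}
K_{n+1}\le n\le\log q_n,\qquad\text{while}\qquad K_n\to\infty .
\end{equation}
Let $V_n$ and $Z_n$ be the sets of Proposition \ref{glue} for the $n$-th resonance and for $(K,K')=(K_n,K_{n+1})$.

\begin{lemma}\label{tower}
For all $n\ge1$ there exist a Hamiltonian $H_n$ on $U(K_n,4\sqrt{q_n})$, a map $\ph_n$ on $V_n$ and a map $\psi_n$ on $Z_n$, which satisfy the conclusions of Proposition \ref{glue} with $H=H_n$ and $H'=H_{n+1}$.
\end{lemma}

\begin{proof}
The Hamiltonian produced at step $n+1$ is an admissible input for step $n$, because $4\sqrt{q_{n+1}}\ge q_n^b$ and $1/q_{n+1}\le\delta_n^2$. For each $N$, start from $H^{(N)}_{N+1}=H_\omega$ and apply Proposition \ref{glue} for $n=N,N-1,\dots,1$.

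For fixed $n$, the resulting objects $H_n^{(N)}$, $\ph_n^{(N)}$, $\psi_n^{(N)}$ are bounded uniformly in $N$, on domains which do not depend on $N$. By Montel's Theorem and a diagonal argument, they converge locally uniformly for every $n$ along a subsequence $N\to\infty$. The closure of $U(K_n,2\sqrt{q_n})$ is a compact subset of $U(K_n,4\sqrt{q_n})$, so the relations \eqref{twoconj} pass to the limit. So do the estimates.
\end{proof}

Up to an affine change of coordinates and a scaling, the Hamiltonian of Theorem \ref{thA} will be $H_1$.

\subsection{Composition of the conjugacies}
Define
\[
D_n=\{|\xi|<1/10:\ \ p_{K_{m+1}}(\xi)<-2\mu_m\ \text{ and }\ p_{K_{m+1}}(\sigma\xi)<-2\mu_m\ \text{ for }1\le m\le n\}.
\]
If $|\xi|<1/10$, then $|I|<1/200$, and $p$ and $p\circ\sigma$ are less than $-2$ by \eqref{pp}. In particular, every $D_n$ contains the set
\[
\Sigma=\{|\xi|<1/10,\ \im Y=0\},
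\]
which itself contains the real ball $B_{1/10}$.

\begin{lemma}\label{comp}
The map $h_n=\ph_1\circ\dots\circ\ph_n$ is defined, holomorphic and symplectic on the $2/q_{n+1}$-neighborhood of $D_n$. On this neighborhood,
\[
H_1\circ h_n=H_{n+1},\qquad\|h_n-\id\|_{C^4}\le C/q_1 .
\]
Moreover $\|h_{n+1}-h_n\|_{C^3(D_{n+1})}\le C/q_{n+1}$.
\end{lemma}

\begin{proof}
Let $m\le n$. Since $p_K$ is affine in $K$ and $p_0<-2$, the inequalities that define $D_n$ remain true with $K_m$ in place of $K_{m+1}$. So
\[
D_n\subset U(K_m,\sqrt{q_m}/2)\cap U(K_{m+1},\sqrt{q_m}/2).
\]
By \eqref{margin}, $V_m$ contains the $q_m^{-C}$-neighborhood of $D_n$.

The maps $\ph_n,\dots,\ph_{m+1}$ move a point by at most $2/q_{m+1}\le2e^{-2\sqrt{q_m}}$ altogether. Hence the composition is defined on the stated neighborhood. The identity follows from \eqref{twoconj}. The estimates follow from the chain rule, since $\|\ph_m-\id\|_{C^4}\le1/q_m$ and $\sum1/q_m\le2/q_1$.
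\end{proof}

\begin{prop}\label{smooth}
The maps $h_n$ converge uniformly on $\Sigma$. The restriction $h$ of their limit to $B_{1/10}$ is a $C^\infty$ symplectic embedding into $\R^4$. It is real analytic on each standard torus, and
\begin{equation}\label{hconv}
H_1\circ h=H_\omega,\qquad\|h-\id\|_{C^1}\le C/q_1,\qquad\|h-h_{n-1}\|_{C^3(B_{1/10})}\le C/q_n .
\end{equation}
\end{prop}

\begin{proof}
Uniform convergence and \eqref{hconv} follow from Lemma \ref{comp}, because $|H_n-H_\omega|\le1/q_n$. The map $h$ is real and symplectic. It is an embedding since it is $C^1$-close to the identity on a ball.

By \eqref{Kn}, $V_m$ contains a complex neighborhood of $B_{1/8}$ of width $1/(Cm)$. Cauchy's inequalities give $\|\ph_m-\id\|_{C^r(B_{1/8})}\le C_rm^r/q_m$ for every $r$. These bounds are summable in $m$, so $h_n$ converges in every $C^r(B_{1/10})$.

Finally, a standard torus of $B_{1/10}$ is the real part of a complex surface $\{I=c,\ |\xi|<1/10\}$ with $c\in\R^2$. This surface lies in $\Sigma$, so the limit of the maps $h_n$ is holomorphic on it.
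\end{proof}

\section{Absence of analytic first integrals}\label{sec:non}

We now use the fact that $K_n\to\infty$. Fix a standard torus $\cT=\{I=c\}\cap\R^4\subset B_{1/30}$, and let $E=\alpha\cdot c$. In this section the constants may depend on $\cT$.

On the complex hypersurface $\Pi=\{H_\omega=E\}$ we write $I=c+\lambda u$. Near $\cT$, the functions $(\log z_1,\log z_2,\lambda)$ are local holomorphic coordinates on $\Pi$. In these coordinates every function $p_K$ is real affine.

\subsection{Choice of the scales}

\begin{lemma}\label{record}
There are infinitely many $n\ge2$ such that
\begin{equation}\label{rec}
K_{m+1}\le(1-3\mu_m)K_{n+1}\qquad\text{for all }1\le m<n .
\end{equation}
\end{lemma}

\begin{proof}
The sequence $a_n=\log K_{n+1}-6\sum_{j<n}\mu_j$ tends to $+\infty$. So there are infinitely many $n$ such that $a_n\ge a_m$ for all $m<n$. For such $n$ and $m$, we have $K_{m+1}/K_{n+1}\le e^{-6\mu_m}\le1-3\mu_m$.
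\end{proof}

\subsection{Complex orbits close to the real torus}

\begin{lemma}\label{orbit}
Let $n$ be large and satisfy \eqref{rec}. Write $K=K_{n+1}$, $q=q_n$ and $\delta=\delta_n$. There are a bounded real number $\beta=\beta_n$ and a curve $\xi(t)\in\Pi$, $0\le t\le\pi/|\delta|$, with the following properties.
\begin{enumerate}
\item[(a)] $\lambda(\xi(t))=i\beta K^{-1}-K^{-3/2}e^{i\delta t}$.
\item[(b)] Each point $\xi(t)$ is joined to a point of $\cT$ by a segment, in the coordinates $(\log z,\lambda)$, which has length $O(K^{-1/2})$ and lies in $D_{n-1}$.
\item[(c)] There is an orbit $\widetilde\xi(t)$ of $H_n$, of energy $E$, with $|\widetilde\xi(t)-\xi(t)|<2/q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ and $v$ be associated with the $n$-th resonance. Put $z^0_j=|c_j|^{1/2}$ and $z'_j=e^{\beta u_j}z_j^0$, where $\beta\in\R$ is determined by $X(z')=K^{-3/2}$. Thus
\[
p(z')=p(z^0)+\beta=-\frac{3\log K}{2q}+O(\delta).
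\]
In particular $p(z')<-1/q$, and $\beta$ tends to $-p(z^0)>3$ as $n\to\infty$.

Define $\lambda(t)$ by the formula in (a). Let $\xi(t)$ be the point of $\Pi$ with $I=c+\lambda(t)u$ and
\[
z_j(t)=z_j'\exp\big(i\alpha_jt+iKu_j(u\cdot c+\lambda(t))\big).
\]

\smallskip\noindent\emph{Proof of (b).}
We have $|z_j(t)|=z_j^0\exp(u_jK^{-1/2}\sin\delta t)$. Join $\xi(t)$ to the point of $\cT$ at which $z_1$ and $z_2$ have the same arguments. This segment has length $O(K^{-1/2})$, so it lies in $\{|\xi|<1/10\}$.

At $\xi(t)$ we have $\im Y=\im\lambda(t)\ge1/K$ and $p_K=p(z')<0$. By \eqref{rec}, for $m<n$,
\[
p_{K_{m+1}}(\xi(t))=p_K(\xi(t))-(K-K_{m+1})\im\lambda(t)<-3\mu_m .
\]
At the real endpoint we have $p_{K_{m+1}}=p<-2$. Since $p_{K_{m+1}}$ is affine, it is less than $-3\mu_m$ on the whole segment. Also $\im Y\ge0$ on the segment, so that $p_{K_{m+1}}\circ\sigma\le p\circ\sigma<-2$ there. This proves (b).

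\smallskip\noindent\emph{Proof of (c).}
Let $\xi'(t)$ be the orbit of $H_\omega$ with $z_j=e^{i\alpha_jt}z_j'$ and $I=c+i\beta K^{-1}u$. It has energy $E$. It is bounded independently of $n$, and by \eqref{pp} it lies in $U(0,q)$.

The Hamiltonian $H'=H_{n+1}\circ T_K^{-1}$ is $\delta^2$-close to $H_\omega$ on $U(0,q^b)$. By \eqref{margin}, the gradient of $H'-H_\omega$ is at most $q^C\delta^2$ on a $q^{-C}$-neighborhood of the orbit $\xi'$. Since $|dH_\omega(\xi'(0))|$ is bounded below, Rouch\'e's Theorem gives a point at distance $O(\delta^2)$ from $\xi'(0)$ at which $H'=E$.

Let $\xi''(t)$ be the orbit of this point under $H'$. The flow of $H_\omega$ is linear and isometric, so the variation of constants formula gives
\[
|\xi''(t)-\xi'(t)|\le q^C|\delta|\qquad(0\le t\le\pi/|\delta|).
\]

By \eqref{shear}, the actions at $S_n^{-1}\xi'(t)$ are $c+i\beta K^{-1}u-K^{-3/2}e^{i\delta t}v$. Recall that $u\cdot v=1$ and $v-u=O(\delta)$. So the point $T_K^{-1}S_n^{-1}\xi'(t)$ has the same coordinates $z$ as $\xi(t)$, and is $O(\delta)$-close to it. The derivative of $T_K^{-1}S_n^{-1}$ is at most $q^C$ near $\xi'(t)$. Hence
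\[
|T_K^{-1}S_n^{-1}\xi''(t)-\xi(t)|\le q^C|\delta| .
\]

The point $T_K^{-1}S_n^{-1}\xi''(t)$ belongs to $Z_n$. Indeed $|X\circ T_K|=(1+o(1))K^{-3/2}$ at this point, and $p_{K_n}(\xi(t))<-3\mu_{n-1}$ by the case $m=n-1$ above. By \eqref{twoconj}, $H_n\circ(\psi_nT_K^{-1}S_n^{-1})=H'$, and the map in parentheses is symplectic. Therefore $\widetilde\xi(t)=\psi_nT_K^{-1}S_n^{-1}\xi''(t)$ is an orbit of $H_n$ of energy $E$. It satisfies (c) because $|\psi_n-\id|\le1/q$.
\end{proof}

\subsection{Non-integrability}

\begin{prop}\label{noint}
Let $\cT\subset B_{1/30}$ be a standard torus. Every real analytic first integral $G$ of the flow of $H_1$, defined on a connected neighborhood of $h(\cT)$ in its energy level, is constant.
\end{prop}

\begin{proof}
Near $\cT$, the real part of $\Pi$ is foliated by the tori $\{\lambda=\text{const}\}$, and the flow of $H_\omega$ is minimal on each of them. So $G\circ h=g(\lambda)$ there, for some smooth function $g$. Suppose that $G$ is not constant. By analyticity, $g$ is not constant near $0$. After replacing $\cT$ by a nearby torus of the same energy, we may assume that $g'(0)\neq0$. Let $P$ be the Taylor polynomial of $g$ of degree $3$ at $0$.

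The level $\{H_1=E\}$ is regular along $h(\cT)$. Using an analytic tubular neighborhood, extend $G$ to a holomorphic function near $h(\cT)$ in $\C^4$. The Poisson bracket $\{H_1,G\}$ vanishes on the real level. It therefore vanishes on the complex level $\{H_1=E\}$ in a fixed neighborhood of $h(\cT)$.

Take $n$ as in Lemma \ref{orbit}, and consider the holomorphic function $G\circ h_{n-1}-P(\lambda)$ on $\Pi$. By \eqref{hconv}, its derivatives of order at most $3$ along $\Pi\cap\R^4$ are $O(1/q)$ at the points of $\cT$. The same is true of its complex derivatives, because $\Pi$ is the complexification of $\Pi\cap\R^4$. By Lemma \ref{comp}, its fourth derivatives are bounded, uniformly in $n$, on the segments of Lemma \ref{orbit}(b). Taylor's formula and Lemma \ref{orbit}(c) give
\[
G\big(h_{n-1}(\widetilde\xi(t))\big)=P\big(i\beta K^{-1}-K^{-3/2}e^{i\delta t}\big)+O(K^{-2})+O(1/q).
\]

The curve $h_{n-1}(\widetilde\xi(t))$ is an orbit of $H_1$ of energy $E$, and it stays within $O(K^{-1/2})$ of $h(\cT)$. So the left-hand side does not depend on $t$. Comparing $t=0$ with $t=\pi/|\delta|$, we find
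\[
2\big(g'(0)+o(1)\big)K^{-3/2}=O(K^{-2})+O(1/q).
\]
By \eqref{Kn}, $K\to\infty$ and $K\le\log q$. Letting $n\to\infty$ along the sequence of Lemma \ref{record}, we get $g'(0)=0$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thA}, \ref{thB} and of the Main Theorems}\label{sec:end}

\subsection{Proof of Theorem \ref{thA}}
The Hamiltonian $H_1$ is holomorphic and $1/q_1$-close to $H_\omega$ on the complex ball of radius $1/5$. Let $h^{\rm aff}(\xi)=h(0)+Dh(0)\xi$. This is a real affine symplectic map, and it is $C/q_1$-close to the identity on that ball.

Replace $H_1$ by $H=H_1\circ h^{\rm aff}$, and $h$ by $(h^{\rm aff})^{-1}\circ h$. Then $h$ is tangent to the identity at $0$, and $H\circ h=H_\omega$. So $H$ has the form \eqref{ham}, and the Taylor series of $h$ is a formal symplectic linearization of $H$. Propositions \ref{smooth} and \ref{noint} give properties (1)--(3) for $R=1/30$, and $|H-H_\omega|\le C/q_1$ on the complex ball of radius $1/15$.

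For general $R$, put $a=30R$ and use $a^2H(\xi/a)$ and $ah(\xi/a)$. We choose $q_1$ so large that $Ca^2/q_1<\e$. \qed

\subsection{Proof of Theorem \ref{thB}}
Apply Theorem \ref{thA} with $\omega=(\varpi,1)$. For small $E>0$, the curve $h(\{r_1=0,\ r_2=E\})$ is a periodic orbit of $H$. Take a small analytic surface transverse to it in the level $\{H=E\}$. The return map $f$ to this surface is real analytic, and it preserves the analytic area form induced by $\Omega$.

The return map of the flow of $H_\omega$ to $\{H_\omega=E,\ y_2=0,\ x_2>0\}$ is $R_\varpi$ in the coordinates $(x_1,y_1)$. So $h$, followed by the projection along the flow onto the transversal, is a smooth area preserving conjugacy between $R_\varpi$ and $f$.

The invariant circles of $f$ are transverse sections of the tori $h(\cT)$. By Theorem \ref{thA}(2) they are analytic, and the conjugacy is analytic on each of them. An analytic first integral of $f$ near such a circle extends along the flow to an analytic first integral near $h(\cT)$ in the energy level. By Theorem \ref{thA}(3) it is constant. Every neighborhood of the fixed point contains invariant circles, so the same conclusion holds there.

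It remains to put $f$ on the round disk. Restrict it to the closed region bounded by one of its invariant circles. A Riemann map onto this region extends analytically across the boundary. It pulls the area form back to an analytic area form on the closed unit disk, which we scale to have total area $\pi$.

The difference between this form and $dx\wedge dy$ has an analytic primitive, whose restriction to the unit circle is exact. After subtracting the differential of a harmonic function, we may assume that this restriction vanishes. Moser's vector field is then analytic and tangent to the circle, and its flow makes the area form standard. \qed

\subsection{Proof of Main Theorems 1 and 1$'$}
In both statements, (i)$\Rightarrow$(ii) is the Bruno--R\"ussmann Theorem, and (ii)$\Rightarrow$(iii) is clear.

Assume that $\omega_1/\omega_2$ is not a Bruno number. Let $H$ be given by Theorem \ref{thA}; its BNF is trivial. If $G$ is an analytic first integral near the origin, property (3) shows that $dG\wedge dH=0$ on $h(\cT)$ for every small standard torus $\cT$. These tori fill a dense subset of a neighborhood of the origin. So $dG\wedge dH\equiv0$, and (iii) fails.

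Assume that $\varpi$ is not a Bruno number. In suitable affine symplectic coordinates centered at its fixed point, the map of Theorem \ref{thB} has the form \eqref{map}. Its BNF is trivial, since it is smoothly conjugate to $R_\varpi$ by an area preserving map. It has no non-constant analytic first integral near that point, so (iii) fails again. \qed

\appendix
\section{Splitting of holomorphic maps close to the identity}

The following lemma is a version, with polynomial bounds, of the splitting lemma of Forstneri\v c \cite[Theorem 4.1]{Fo}. We use H\"ormander's estimate \cite[Theorem 4.4.2]{Ho} in this form. If $W\subset\C^4$ is open and pseudoconvex, and $\theta$ is a $\bar\partial$-closed $(0,1)$-form in $L^2(W)$, then $\bar\partial F=\theta$ has a solution with
\[
\int_W|F|^2(1+|\xi|^2)^{-2}\le\int_W|\theta|^2 .
\]

\begin{lemma}\label{split}
There is an absolute constant $C_0$ with the following property. Let $0<\eta\le1/2$, and let $W\subset\{|\xi|\le1/\eta\}$ be open and pseudoconvex. Suppose that $W=A\cup B$, where $A$ and $B$ are open and $\dist(W\smallsetminus A,W\smallsetminus B)\ge4\eta$. Let $\gamma:A\cap B\to\C^4$ be holomorphic, with
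\[
\e:=\|\gamma-\id\|_{A\cap B}\le\eta^{3C_0}.
\]
Then $W^\eta=A^\eta\cup B^\eta$, and there are holomorphic maps $g_A:A^\eta\to A$ and $g_B:B^\eta\to B$, which are $\eta^{-C_0}\e$-close to the identity, such that
\[
\gamma\circ g_A=g_B\qquad\text{on }A^\eta\cap B^\eta .
\]
If $A$ and $B$ are $\sigma$-invariant and $\gamma$ is real-symmetric, then $g_A$ and $g_B$ can be chosen real-symmetric.
\end{lemma}

\begin{proof}
In this proof the constants $C$ are absolute. Let $0\le s\le\eta$. The set $W^s$ is pseudoconvex, and $(A\cap B)^s=A^s\cap B^s$. A point of $W^s\smallsetminus A^s$ lies within distance $s$ of $W\smallsetminus A$, and likewise for $B$. So the sets $W^s\smallsetminus A^s$ and $W^s\smallsetminus B^s$ are at distance at least $2\eta$ from each other. In particular $W^s=A^s\cup B^s$.

\smallskip\noindent\emph{The linear problem.}
Choose a smooth function $\chi:\C^4\to[0,1]$ with $|\nabla\chi|\le C/\eta$, equal to $0$ near $W^s\smallsetminus B^s$ and to $1$ near $W^s\smallsetminus A^s$. Let $f:A^s\cap B^s\to\C^4$ be bounded and holomorphic. The form $f\,\bar\partial\chi$, extended by zero, is smooth and $\bar\partial$-closed on $W^s$. Let $F$ be H\"ormander's solution of $\bar\partial F=f\,\bar\partial\chi$. Then
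\[
f_A=F-\chi f\ \text{ on }A^s,\qquad f_B=F+(1-\chi)f\ \text{ on }B^s
\]
are holomorphic, and $f_B-f_A=f$ on $A^s\cap B^s$. Their $L^2$ norms are at most $\eta^{-C}\|f\|$. By the mean value inequality, for $0<d\le\eta$,
\begin{equation}\label{lin}
\|f_A\|_{A^{s+d}}+\|f_B\|_{B^{s+d}}\le d^{-C}\|f\|_{A^s\cap B^s}.
\end{equation}
In the real-symmetric case we replace $f_A$ by $\frac12(f_A+\sigma f_A\sigma)$, and likewise for $f_B$.

\smallskip\noindent\emph{The iteration.}
Put $d_j=2^{-j}\eta/8$, $s_0=0$ and $s_{j+1}=s_j+4d_j$, so that $s_j\to\eta$. Let $\gamma_0=\gamma$. Given $\gamma_j=\id+f_j$ on $A^{s_j}\cap B^{s_j}$, with $\|f_j\|=\e_j$, write $f_j=f_{j,B}-f_{j,A}$ as above and set
\[
\gamma_{j+1}=(\id+f_{j,B})^{-1}\circ\gamma_j\circ(\id+f_{j,A}).
\]
If $\e_j$ is smaller than a suitable power of $d_j$, then \eqref{lin} and Cauchy's inequalities show that $\gamma_{j+1}$ is well defined on $A^{s_{j+1}}\cap B^{s_{j+1}}$. On this set,
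\[
\gamma_j\circ(\id+f_{j,A})=\id+f_{j,B}+\big(f_j\circ(\id+f_{j,A})-f_j\big).
\]
Hence $\e_{j+1}\le d_j^{-C}\e_j^2$.

If $C_0$ is large enough, it follows by induction that $\e_j\le\e^{(3/2)^j}$, and that the smallness condition holds at each step. The compositions $(\id+f_{0,A})\circ\dots\circ(\id+f_{j,A})$ converge uniformly on $A^\eta$ to a map $g_A$. The analogous compositions converge on $B^\eta$ to a map $g_B$. Both limits are $\eta^{-C_0}\e$-close to the identity. Since $\gamma_j\to\id$, they satisfy $\gamma\circ g_A=g_B$.
\end{proof}

\end{document}
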